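\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\gp}{\texttt{grid-pack}}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\LP}{LP}
\DeclareMathOperator{\shape}{shape}
\DeclareMathOperator{\enc}{enc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\E}{E}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{hypothesis}{Hypothesis}

\title{Beyond the Harmonic Ratio for Packing\\ $d$-dimensional Cuboids Into Bins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $d$-dimensional geometric bin packing ($d$BP) for fixed $d$, and its
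multiple-choice generalization, which covers orthogonal rotations.
For $d\ge4$, the best asymptotic approximation ratio (AAR) known for these problems has been
$T_\infty^{d-1}$, where $T_\infty\approx1.691$ (Caprara 2008, Sharma 2020).
We give a polynomial-time algorithm with AAR $(14/9)^{d-1}+\eps$.
This improves the best known ratio for every $d\ge3$, with or without rotations.
For $d=3$ it gives $2.42$, where $2.54$ was known.

We then show that an exponential ratio is necessary.
Unless 3SAT on $m$ clauses has a randomized $2^{\widetilde O(\sqrt m)}$-time algorithm,
there is a constant $c>1$ such that, for every large fixed $d$,
no polynomial-time algorithm for $d$BP has AAR $c^d$.
Under this hypothesis the best possible AAR is therefore $2^{\Theta(d)}$.
No lower bound growing with $d$ was known for fixed $d$.
In contrast, if the bins may be enlarged by a factor of $1+\eps$, our algorithm is an asymptotic
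approximation scheme in every fixed dimension.
\end{abstract}

\section{Introduction}

In the $d$-dimensional bin packing problem ($d$BP), the input is a set of axis-parallel cuboids,
called \emph{items}, with sides in $(0,1]$. The items have to be translated into unit cubes, called
\emph{bins}, so that their interiors are disjoint. The goal is to use as few bins as possible.
Throughout, $d\ge2$ is fixed, so the degree of a polynomial running time may depend on $d$.
We measure an algorithm $\mathcal A$ by its asymptotic approximation ratio (AAR),
\[ \limsup_{m\to\infty}\ \sup_{I:\,\opt(I)=m}\ \frac{\mathcal A(I)}{\opt(I)}, \]
where $\mathcal A(I)$ is the number of bins it uses and $\opt(I)$ is the minimum number.

Caprara~\cite{caprara} obtained AAR $T_\infty^{d-1}+\eps$ by applying the harmonic rounding of Lee
and Lee~\cite{leelee} in $d-1$ dimensions. Each rounded dimension costs a factor of
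$T_\infty\approx1.691$. This raises two questions. Can a dimension be rounded more cheaply?
And must the ratio be exponential in $d$ at all? We answer both in the affirmative, the second
under a complexity hypothesis.

\subsection{Prior Work}

Sharma~\cite{sharma} extended Caprara's ratio to rotations and to the multiple-choice problem
defined below. To our knowledge, nothing better is known for $d\ge4$.
For 2BP, Jansen and Pr\"adel~\cite{jp2d} obtained AAR $1.5+\eps$, and Bansal and Khan~\cite{bk}
obtained $1.406$. For 3BP without rotations, Kar, Khan and Rau~\cite{kkr} obtained
$3T_\infty/2+\eps\approx2.54$.

For strip packing, the ratio $T_\infty^{d-1}+\eps$ of \cite{caprara,sharma} has been improved for
$d=3$, to $1.5+\eps$ without rotations~\cite{jp3d} and $2.25$ with rotations~\cite{evs}.
With slightly enlarged bins or strips, approximation schemes are known for 2BP~\cite{bcks} and for
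3D strip packing~\cite{kkr}.

On the negative side, 2BP has no asymptotic approximation scheme unless
$\mathrm P=\mathrm{NP}$~\cite{bcks}. The explicit bound $1+1/2196$ of~\cite{cc} has remained the best
one for every fixed $d$. Ray and Sandeep~\cite{rs} proved hardness $d^{1-\eps}$ when $d$ is part of
the input. They also showed that the approach behind the $\Omega(\log d)$ hardness of vector bin
packing~\cite{sandeep} does not carry over to $d$BP with fixed $d$.
The dependence on $d$ is one of the ten open problems in the survey~\cite{survey}.

\subsection{Multiple-Choice Packing}

An instance of $d$D multiple-choice bin packing ($d$MCBP)~\cite{sharma} is a family $\Ical$ of
disjoint sets of items, called \emph{itemsets}. An \emph{assortment} consists of one item from each
itemset. We have to find an assortment and pack it into the fewest bins.
Singleton itemsets give $d$BP. Letting each itemset list the permitted orientations of one cuboid
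gives $d$BP with rotations.

\subsection{Our Contributions}

In Sections~\ref{sec:stretch} and~\ref{sec:algo} we prove the following.

\begin{theorem}\label{thm:upper}
For every fixed $d\ge2$ and $\eps>0$, a deterministic polynomial-time algorithm packs any
$d$MCBP instance $\Ical$ into at most $((14/9)^{d-1}+\eps)\opt(\Ical)+O_{d,\eps}(1)$ bins.
\end{theorem}

\begin{center}
\begin{tabular}{|l|c|c|c|c|}
\hline
$d$ & 2 & 3 & 4 & 5\\ \hline
Previous AAR for $d$BP & 1.406 & 2.537 & 4.836 & 8.178\\
Previous AAR for $d$MCBP & 1.692 & 2.860 & 4.836 & 8.178\\
Theorem~\ref{thm:upper} & 1.556 & 2.420 & 3.765 & 5.856\\ \hline
\end{tabular}
\end{center}

The algorithm solves a linear program over a constant number of container shapes.
In the analysis, we deform an optimal packing by a random monotone map in each of $d-1$ dimensions
and then sample it on a shifted grid. The maps play the role of the dual feasible functions
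in~\cite{fs,caprara,sharma}, but they use an item's position as well as its length.
As in~\cite{jp2d}, the remaining dimension is handled by linear grouping~\cite{fl}.

In Section~\ref{sec:lower} we prove an exponential lower bound, already for $d$BP.

\begin{hypothesis}\label{hyp}
No bounded-error randomized algorithm decides 3SAT on $m$ clauses in time
$2^{\sqrt m(\log m)^{O(1)}}$.
\end{hypothesis}

\begin{theorem}\label{thm:lower}
Assume Hypothesis~\ref{hyp}. There are absolute constants $c>1$ and $d_0$ such that, for every fixed
$d\ge d_0$, no polynomial-time algorithm for $d$BP has AAR at most $c^d$.
\end{theorem}

We do not assume the Exponential Time Hypothesis. The revised version of~\cite{manurangsi} reports
that it has been refuted, by an algorithm whose running time is still $2^{n^{1-o(1)}}$.
That paper proposes instead Almost-ETH, which rules out time $2^{m^{1-\gamma}}$ for every
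$\gamma>0$. Hypothesis~\ref{hyp} follows from the randomized form of the single case $\gamma=0.49$.

The reduction uses several known ideas. Pinwheels with perturbed sides were used by Bansal and
Khan~\cite{bk} to bound rounding-based algorithms for 2BP. Our rank argument is of the kind used
for Sperner capacity~\cite{blokhuis,cfgls}. The source problem is built by birthday
repetition~\cite{aim}, with the counting argument of Manurangsi~\cite{manurangsi} and subsampling
as in~\cite{gapeth}. Following Feige and Kilian~\cite{fk}, we use zero knowledge to obtain a covering
problem. For this we use a three-party sharing in the style of~\cite{ikos,zkboo}.

Theorems~\ref{thm:upper} and~\ref{thm:lower} give the order of the exponent, but they do not
determine the base. Our constant $c$ is extremely close to $1$. We also do not know whether
Theorem~\ref{thm:lower} holds assuming only $\mathrm P\ne\mathrm{NP}$.

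In Appendix~\ref{sec:other} we obtain AAR $1+\eps$ with bins enlarged by a factor of $1+\eps$, and
AAR $(14/9)^{d-2}+\eps$ for multiple-choice strip packing.

\section{Preliminaries}

Let $[n]=\{1,\dots,n\}$. The side of item $i$ in dimension $j$ is $\ell_j(i)$. The first $d-1$ sides
form its \emph{base}, and $\ell_d(i)$ is its \emph{height}. Placed items are open boxes. Two of them
are \emph{separated} in a dimension if their projections to it are disjoint, and otherwise they
\emph{overlap} in it. In a packing, any two items of a bin are separated in some dimension.

We use three known results.

\begin{lemma}[\cite{caprara,sharma}]\label{lem:vol}
Let $I$ be a set of $s$-dimensional items, where $s\ge1$ is fixed. In polynomial time, $I$ can be
packed into
\begin{enumerate}
\item[(a)] at most $4^s+2^s\vol(I)$ bins;
\item[(b)] at most $\lceil(1-2/k)^{-s}\vol(I)\rceil$ bins, if all sides are at most $1/k$ for an
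integer $k\ge3$.
\end{enumerate}
\end{lemma}

Both parts follow from the analysis of $\mathtt{fullh}_k$ in~\cite[Section 4]{sharma}.
That algorithm uses fewer than $Q+\vol(f_k(I))$ bins, where $f_k$ is harmonic rounding and
$Q\le k^s$ is the number of item types. For (a), note that $f_4(x)\le2x$. For (b), we have $Q=1$ and
$f_k(x)=kx/(k-2)$.

\begin{theorem}[Dinur~\cite{dinur}; see \cite{manurangsi} for this form]\label{thm:pcp}
There is a polynomial-time map from 3SAT formulas with $m$ clauses to 3SAT formulas with
$m(\log m)^{O(1)}$ clauses in which each variable occurs $O(1)$ times.
It preserves satisfiability. If the input is unsatisfiable, every assignment violates a constant
fraction of the output clauses.
\end{theorem}

\begin{theorem}[Nikiforov~\cite{nikiforov}]\label{thm:nik}
For all $r\ge2$ and $\alpha>0$ there is $\alpha'>0$ such that, for large $n$, every $n$-vertex graph
with at least $\alpha n^r$ cliques of size $r$ contains a complete $r$-partite subgraph whose parts
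all have size at least $\alpha'\ln n$.
\end{theorem}

\section{Stretching One Dimension}\label{sec:stretch}

To round side lengths up, we need some free space around each item. We create it by deforming the
axis at random. An item may disappear in one outcome, provided that other outcomes have room for
several copies of it.

\begin{definition}\label{def:stretch}
Fix a margin $\eta>0$. A \emph{stretch} is a nondecreasing map $F:[0,1]\to[0,1]$.
The \emph{slot} of an interval $(a,b)$ of length $\ell$ is $(F(a),F(b))$.
For an integer $n\ge0$, we say that $F$ \emph{gives $n$ copies} of the interval if
\begin{enumerate}
\item[(i)] $F(b)-F(a)\ge(1+\eta)n\ell$, or
\item[(ii)] $F(b)-F(a)=1$, $n\le6$ and $n\ell\le1$.
\end{enumerate}
Let $n_F(a,b)$ be the largest such $n$. A random stretch $F$ has \emph{efficiency $p$} on a family of
intervals if $\E[n_F(a,b)]\ge p$ for each of them.
\end{definition}

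Disjoint intervals have disjoint slots. Condition (ii) needs no margin because our grid will contain
the values $1,1/2,\dots,1/6$ exactly.

\begin{theorem}\label{thm:scheme}
For every $p<9/14$ there are a margin $\eta>0$ and a random stretch with efficiency $p$ on all
subintervals of $[0,1]$.
\end{theorem}

The stretch is chosen from nine explicit piecewise linear maps. We list them and prove
Theorem~\ref{thm:scheme} in Appendix~\ref{sec:scheme}.
No random stretch has efficiency above $2/3$, since $2n_F(0,0.6)+n_F(0.6,1)\le2$ for every $F$.
So this approach cannot give a base below $3/2$.

\section{Better Algorithm for $d$MCBP (\gp)}\label{sec:algo}

The algorithm has rational parameters $\eps,\eta\in(0,1)$. In this section, a \emph{constant} may
depend on $d$, $\eps$ and $\eta$.

\subsection{Containers and Configurations}

Let $k=\lceil4d/\eps\rceil$, so that $(1-2/k)^{-d}\le1+\eps$. For a threshold $\theta\in(0,1)$, put
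\[ D=60\left\lceil\frac1{\eta\theta}\right\rceil,\qquad
D'=\left\lceil\frac{12D^{d-1}}{\eps\theta}\right\rceil,\qquad \theta'=\frac1{kD'}. \]
A side is \emph{long} if it exceeds $\theta$, and \emph{short} if it is at most $\theta'$.
An item is \emph{regular} if each of its sides is long or short. Otherwise it is \emph{medium}.

Let $\theta_1=1/2$ and $\theta_{s+1}=\theta_s'$. A \emph{guess} is a pair $(\theta,H)$, where
$\theta=\theta_s$ for some $s\le\lceil d2^d/\eps\rceil$, and $H$ consists of $\theta$, $1$, and at
most $D^{2d-2}/(\eps\theta)$ long heights of input items.

Fix a guess. Let $\Tcal$ be the set of cuboids with base sides in $\{1/D,2/D,\dots,1\}$ and height in
$H\cup\{1/D'\}$. We call them \emph{shapes}, and their copies \emph{containers}.
A \emph{configuration} is a vector $C\in\mathbb Z_{\ge0}^\Tcal$ such that $C_t$ containers of each
shape $t$ fit together in one bin.

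For a regular item $i$, let $\shape(i)$ be obtained by rounding each side up to the next value
allowed in $\Tcal$. A short base side becomes $1/D$ and a short height becomes $1/D'$. Long sides
become larger than these values, so the shape tells us which sides of $i$ are short.
The \emph{demand} of $i$ is the fraction of a container that it needs:
\[ w(i)=\prod_{j:\ \ell_j(i)\text{ short}}\frac{\ell_j(i)}{\ell_j(\shape(i))}. \]
Let $\LP(\theta,H)$ be the following linear program in variables $x_C,y_i\ge0$:
\begin{align*}
\min\quad&\sum_Cx_C+2^d\sum_{i\text{ medium}}\vol(i)\,y_i\\
\text{where}\quad&\sum_{i\in I}y_i=1&&\text{for each }I\in\Ical,\\
&\sum_CC_t\,x_C\ \ge\sum_{i\text{ regular},\ \shape(i)=t}w(i)\,y_i&&\text{for each }t\in\Tcal.
\end{align*}

\begin{theorem}[Structural theorem]\label{thm:struct}
Suppose an assortment of $\Ical$ is packed into $m$ bins. For each $j<d$, suppose some random stretch
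with margin $\eta$ has efficiency $p_j>0$ on the projections of the packed items to dimension $j$.
Let $P=\prod_{j<d}1/p_j$. Then, for some guess, $\LP(\theta,H)$ has value at most
$((1+\eps)P+2\eps)m$.
\end{theorem}

\begin{proof}[Proof outline]
We choose $\theta$ so that medium items have little volume. In each base dimension, we apply the
stretch and give each item one grid cell for every point of a randomly shifted grid in its slot.
This yields containers that do not overlap and that meet, in expectation, a $1/P$ fraction of each
item's demand. We then round short heights by sampling again, and long heights by linear grouping.
The full proof is in Appendix~\ref{sec:struct}.
\end{proof}

\subsection{Correctness and Running Time of \gp}

Algorithm~\ref{algo} solves the linear program and rounds it. The stretches appear only in the
analysis.

\begin{algorithm}[ht]
\caption{\gp$(\Ical,\eps,\eta)$: returns a bin packing of an assortment of $\Ical$.}\label{algo}
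\begin{algorithmic}[1]
\State Find the guess for which $\LP(\theta,H)$ is smallest, and an optimal extreme point $(x,y)$.
\State From each itemset on which $y$ is not integral, put any one item into a bin of its own.
\State From each other itemset, choose the item with $y_i=1$.
\State For each configuration $C$, open $\lceil(1+\eps)x_C\rceil$ bins holding the containers of $C$.
\State Pack the chosen regular items into containers of their shapes, using Lemma~\ref{lem:vol}(b).
\State Pack the chosen medium items into new bins, using Lemma~\ref{lem:vol}(a).
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:round}
\gp\ runs in polynomial time and uses at most $(1+\eps)z+O(1)$ bins, where $z$ is the smallest value
of $\LP(\theta,H)$ over all guesses.
\end{theorem}

\begin{proof}
There are polynomially many guesses. For each guess, $|\Tcal|$ is bounded by a constant, and a bin
holds at most $D^{d-1}D'$ containers. So there are constantly many candidate configurations.
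To test one, we try all ways of choosing a separating dimension and an order for each pair of
containers, and solve the resulting linear inequalities.

An extreme point has at most $|\Ical|+|\Tcal|$ positive variables, and each itemset has at least one.
So line 2 uses at most $|\Tcal|$ bins.

Let $W_t$ be the total demand of the chosen items of shape $t$. Line 4 opens at least
$\lceil(1+\eps)W_t\rceil$ containers of that shape. If these items have no short side, each has
demand $1$ and gets its own container. Otherwise, ignore the long dimensions, in which every such
item fits, and scale the container to a unit cube. The items now have sides at most $1/k$ and total
volume $W_t$. By Lemma~\ref{lem:vol}(b), the containers suffice.

Line 4 uses at most $(1+\eps)\sum_Cx_C+O(1)$ bins. Line 6 uses at most
$2^d\sum_{i\text{ medium}}\vol(i)y_i+4^d$ bins.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
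Take $p<9/14$, and take $\eta$ from Theorem~\ref{thm:scheme}. Apply Theorem~\ref{thm:struct} to an
optimal packing, with $p_j=p$ for all $j$. By Theorem~\ref{thm:round}, \gp\ uses at most
\[ (1+\eps)\bigl((1+\eps)p^{-(d-1)}+2\eps\bigr)\opt(\Ical)+O(1) \]
bins. Now let $p$ be close enough to $9/14$ and let $\eps$ be small enough.
\end{proof}

\subsection{$d$BP with Rotations}

A cuboid has at most $d!$ orientations, so the reduction to $d$MCBP takes linear time.
The permitted orientations may differ from item to item. The bin need not be a cube, because we can
list the orientations first and scale the axes afterwards.

\section{Exponential Lower Bound for $d$BP}\label{sec:lower}

Fix an integer $h\ge1$. We build instances of dimension $O(h)$ with a gap of $2^{h-24}$.
In this section, $m$ is the number of clauses of a formula, and asymptotic notation refers to
$m\to\infty$ with $h$ fixed.

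\subsection{Covering Tuples by Product Sets}

We reduce from the problem of covering a multiset of $17$-tuples by small product sets.
The next lemma is proved in Appendix~\ref{sec:tags}.

\begin{lemma}\label{lem:tags}
Given a 3SAT formula $\varphi$ with $m$ clauses, a randomized algorithm running in time
$2^{\sqrt m(\log m)^{O(1)}}$ outputs positive integers $\kappa,t,M$, sets $V_1,\dots,V_{17}$ of
\emph{tags}, and multiplicities $\mu:V_1\times\dots\times V_{17}\to\mathbb Z_{\ge0}$.
The numbers $\kappa$, $M$, $|V_b|$ are at most $2^{\sqrt m(\log m)^{O(1)}}$, and
\[ M\to\infty,\qquad t=o(\log\kappa),\qquad\max\mu\le\kappa^{o(1)}. \]
With $R=\kappa^h$, the following hold with probability $1-o(1)$.
\begin{enumerate}
\item[(a)] $\sum_\tau\mu(\tau)\ge2^{-19}MR^{17}$.
\item[(b)] If $\varphi$ is satisfiable, there are $M$ product sets $U_1\times\dots\times U_{17}$,
with $U_b\subseteq V_b$ and $|U_b|\le R$, such that each tuple $\tau$ lies in at least $\mu(\tau)$ of
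them.
\item[(c)] If $\varphi$ is unsatisfiable, there are no sets $X_b\subseteq V_b$ $(b\in[17])$ of size
$t$ such that any two tags from different sets occur together in a tuple of positive multiplicity.
\end{enumerate}
\end{lemma}

\subsection{The Instance}

Let $q=5h$ and $Q=2^{102}$. A \emph{pattern} is an element of $\{0,1\}^q$. Fix a map $\enc$ from
patterns to $[Q]^h$ such that
\begin{equation}\label{eq:code}
\enc(u)\text{ and }\enc(u')\text{ agree in fewer than }h/17\text{ places whenever }u\ne u'.
\end{equation}
The codewords can be chosen greedily, since each one excludes at most a
$2^hQ^{-h/17}=2^{-q}$ fraction of $[Q]^h$.

A \emph{class} is a tuple $k=(k_1,\dots,k_{17})$ of patterns. For $j\in[h]$, let
\[ k[j]=(\enc(k_1)_j,\dots,\enc(k_{17})_j)\in[Q]^{17}, \]
and let $k[j]_{-b}$ be this vector without coordinate $b$. Assign distinct rationals
$\xi(v)\in(0,0.05)$, evenly spaced, to the tags.

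For each class $k$ and tuple $\tau=(v_1,\dots,v_{17})$, the instance has $2^{17q}\mu(\tau)$ copies of
an item $(k,\tau)$. There are three kinds of dimensions, in which the item has the following sides.
\begin{itemize}
\item \emph{Block dimensions.} For each $b\in[17]$, block $b$ consists of $q$ planes, that is, $q$
pairs of dimensions. In each of these planes the item has a \emph{major} side $0.6+\xi(v_b)$ and a
\emph{minor} side $0.4-\xi(v_b)$. The $q$ bits of $k_b$ give its orientations in the $q$ planes.
\item \emph{Guard dimensions} $(j,a)\in[h]\times[Q]^{17}$. The side is $0.4$ if $a=k[j]$. It is $1$
if $a$ differs from $k[j]$ in exactly one coordinate. Otherwise it is $0.6$.
\item \emph{Thin dimensions} $(j,b,a)\in[h]\times[17]\times[Q]^{16}$. The side is $1/\kappa$ if
$a=k[j]_{-b}$. Otherwise it is $1$.
\end{itemize}
The total dimension is $c_0h$, where $c_0=170+Q^{17}+17Q^{16}$. Let $\Gamma=4^{17q}R^{17}$.
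If Lemma~\ref{lem:tags}(a) holds, there are at least $2^{-19}M\Gamma$ items.

The three kinds have the following roles. A block can be well filled only by items that share a tag.
The guards are of little use for separating items whose classes differ in just one block.
The thin dimensions force the $17$ shared tags to vary independently, which yields a product set.

\subsection{Satisfiable Formulas}

\begin{lemma}\label{lem:yes}
If the product sets of Lemma~\ref{lem:tags}(b) exist, the items fit into $M$ bins.
\end{lemma}

\begin{proof}
It suffices to pack into one bin $2^{17q}$ copies of every item $(k,\tau)$ with $\tau$ in a given
product set $U_1\times\dots\times U_{17}$. Give the tags of each $U_b$ distinct addresses in
$[\kappa]^h$.

In thin dimension $(j,b,k[j]_{-b})$, divide $[0,1]$ into $\kappa$ equal parts, and place the item in
the part named by digit $j$ of the address of $v_b$. In a guard dimension, place a side of length
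$0.4$ at $(0,0.4)$ and a side of length $0.6$ at $(0.4,1)$. In each plane of block $b$, put
$x=0.6+\xi(v_b)$ and $x'=1-x$, and consider the pinwheel of four disjoint rectangles
\[ (0,x)\times(0,x'),\quad(x,1)\times(0,x),\quad(x',1)\times(x,1),\quad(0,x')\times(x',1). \]
Two of them have the item's orientation. The $2^{17q}$ copies make all possible choices between
these two rectangles in the $17q$ planes.

Consider two placed copies, of $(k,\tau)$ and $(k',\tau')$.
\begin{itemize}
\item Suppose $k$ and $k'$ differ in at least two blocks. By \eqref{eq:code}, for some $j$ the
vectors $k[j]$ and $k'[j]$ differ in at least two coordinates. The copies are separated in guard
dimension $(j,k[j])$.
\item Suppose they differ only in block $b$. Then $k[j]_{-b}=k'[j]_{-b}$ for all $j$.
If $v_b\ne v_b'$, the addresses separate the copies in a thin dimension. If $v_b=v_b'$, the copies
use the same pinwheels in block $b$, and in some plane they have different orientations.
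\item Suppose $k=k'$. If $\tau\ne\tau'$, the addresses separate the copies. If $\tau=\tau'$, they use
different rectangles of some pinwheel.\qedhere
\end{itemize}
\end{proof}

\subsection{Unsatisfiable Formulas}

Fix any packing of some of the items into one bin.

In block and guard dimensions every side exceeds $1/3$, so its interval contains $1/3$ or $2/3$.
Define the item's \emph{bit} in that dimension to be $0$ if the interval contains $1/3$, and $1$
otherwise. Two items with the same bit overlap in that dimension.

Choose a random bit for each guard dimension. \emph{Keep} an item if it has the chosen bit in each of
its $h$ guard dimensions of length $0.4$. Fix a choice that keeps at least a $2^{-h}$ fraction of the
items. Two kept items whose classes differ in at most one block overlap in every guard dimension.
Indeed, if one of them has side $0.4$, then the other has side $1$, or has side $0.4$ and the same
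bit. Otherwise both sides exceed $1/2$.

The \emph{state} of an item in block $b$ consists of its pattern $k_b$ and the bits of its $q$ minor
sides there. Two items with the same state in block $b$ overlap in all dimensions of that block.
The \emph{state} $\omega$ of an item is the list of its states in all blocks. There are $4^{17q}$
possible states.

Let $y$ be a point of the open unit cube spanned by the thin dimensions. By the last two paragraphs,
at most one kept item of state $\omega$ has $y$ in its projection. Call it $i(\omega,y)$ if it
exists. Each item's projection has measure $\kappa^{-17h}=R^{-17}$. Hence, for uniformly random
$\omega$ and $y$,
\begin{equation}\label{eq:count}
\text{number of items in the bin}\ \le\ 2^h\,\Gamma\cdot\Pr[i(\omega,y)\text{ exists}].
\end{equation}

\begin{lemma}\label{lem:rank}
Let $X$ be a set of items in the bin, any two of which are separated in a dimension of block $b$.
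Suppose any two of them have different $b$-th tags or the same pattern $k_b$. Then $|X|\le3^q$.
\end{lemma}

\begin{proof}
Let $z(i)\in\{0,1\}^{2q}$ list the bits of item $i$ in block $b$. Let $f_i(z)$ be $1$ if $z$ agrees
with $z(i)$ in the $q$ minor dimensions of $i$, and $0$ otherwise. This function is a product of one
affine function for each plane. So all the $f_i$ lie in a real vector space of dimension $3^q$.

Order $X$ by increasing $\xi(v_b)$, breaking ties arbitrarily. Let $i'$ precede $i$, and let their
tags be $v_b'$ and $v_b$. In a major dimension of $i$, the two sides add up to more than $1$.
This is clear if the side of $i'$ is also major. If it is minor, the patterns differ, so the tags
differ, and the sum is $1+\xi(v_b)-\xi(v_b')>1$.

Thus $i$ and $i'$ are separated in a minor dimension of $i$, and their bits differ there.
So $f_i(z(i'))=0$, while $f_i(z(i))=1$. The functions $f_i$ are therefore linearly independent.
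\end{proof}

A \emph{$b$-neighbor} of a state $\omega$ is a state that agrees with $\omega$ outside block $b$ and
has a different pattern in block $b$. Such a neighbor $\omega'$ is a \emph{$b$-partner} of
$(\omega,y)$ if $i(\omega,y)$ and $i(\omega',y)$ both exist and have the same $b$-th tag.

Fix $b$, $y$ and the states outside block $b$. The corresponding items $i(\omega,y)$ overlap in every
dimension outside block $b$. Those without a $b$-partner satisfy the conditions of
Lemma~\ref{lem:rank}. Since block $b$ has $4^q$ states,
\begin{equation}\label{eq:lonely}
\Pr[i(\omega,y)\text{ exists, but }(\omega,y)\text{ has no }b\text{-partner}]\le(3/4)^q.
\end{equation}

\begin{lemma}\label{lem:partners}
Suppose the conclusion of Lemma~\ref{lem:tags}(c) holds. Fix $\delta>0$, a state $\omega$, and a
$b$-neighbor $\omega^b$ of $\omega$ for each $b\in[17]$. Let $Y$ be the set of $y$ such that
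$\omega^b$ is a $b$-partner of $(\omega,y)$ for every $b$. For $m$ large enough in terms of $h$ and
$\delta$, the measure of $Y$ is less than $\delta$.
\end{lemma}

\begin{proof}
Suppose the measure is at least $\delta$. Let $k$ and $k^b$ be the classes of $\omega$ and
$\omega^b$. By \eqref{eq:code}, there is one index $j$ with $\enc(k^b_b)_j\ne\enc(k_b)_j$ for all
$17$ values of $b$. Let $e_b$ be the thin dimension $(j,b,k[j]_{-b})$. Items of class $k$ have side
$1/\kappa$ in $e_b$. For $b'\ne b$, items of class $k^{b'}$ have side $1$ in $e_b$, so
$i(\omega^{b'},y)$ does not depend on $y_{e_b}$.

Fix all thin coordinates other than $e_1,\dots,e_{17}$ so that the resulting slice of $Y$ has measure
at least $\delta$. We keep the name $Y$ for this slice. On it, the $b$-th tag of $i(\omega^b,y)$ is a
partial function $\psi_b$ of $y_{e_b}$ alone. For $y\in Y$, the item $i(\omega,y)$ is a copy of
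\[ \bigl(k,(\psi_1(y_{e_1}),\dots,\psi_{17}(y_{e_{17}}))\bigr). \]
In particular, this tuple of tags has positive multiplicity.

Call $v\in V_b$ \emph{heavy} if $\psi_b^{-1}(v)$ has measure more than $\kappa^{-1/2}$. Each $V_b$
has at most $\kappa^{1/2}$ heavy tags. On a line in direction $e_b$, the other $16$ tags are fixed.
So the points of $Y$ on this line with $\psi_b=v$ are covered by copies of a single item. There are
at most $\kappa^{o(1)}$ copies, and each covers length $1/\kappa$. Hence the points of $Y$ with some
heavy tag have measure at most $\kappa^{-1/2+o(1)}$. Removing them leaves a set $Y'$ of measure at
least $\delta/2$.

Sample $n=\lfloor\kappa^{1/6}\rfloor$ independent uniform points on each of the $17$ axes.
With probability at least $\delta/4$, the set $Y'$ contains at least $(\delta/4)n^{17}$ points of the
resulting grid. The probability that two sample points on one axis have the same non-heavy tag is at
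most $17n^2\kappa^{-1/2}=o(1)$. Fix a sample for which the first event occurs and the second does
not.

Join two sample points on different axes if they are coordinates of a common grid point in $Y'$.
This graph has $17n$ vertices and at least $(\delta/4)n^{17}$ cliques of size $17$. By
Theorem~\ref{thm:nik}, it has a complete $17$-partite subgraph with parts of size
$\Omega(\log\kappa)$, which is at least $t$. Points on the same axis are not adjacent, so each part
lies on its own axis. The points of a part have distinct tags. Any two tags from different parts
occur together in a tuple of positive multiplicity. This contradicts Lemma~\ref{lem:tags}(c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $h=\lfloor d/c_0\rfloor$. Build the instance above, and give all items side $1$ in the remaining
dimensions. This takes time $2^{\sqrt m(\log m)^{O(1)}}$. Assume that (a)--(c) of
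Lemma~\ref{lem:tags} hold. By \eqref{eq:count}, $\opt\ge2^{-19-h}M$, which tends to infinity.

If $\varphi$ is satisfiable, then $\opt\le M$ by Lemma~\ref{lem:yes}.

Suppose $\varphi$ is unsatisfiable. The number of choices of $\omega,\omega^1,\dots,\omega^{17}$
depends only on $h$. So, by Lemma~\ref{lem:partners}, the probability that $(\omega,y)$ has a
$b$-partner for every $b$ is $o(1)$. By \eqref{eq:count} and \eqref{eq:lonely}, for large $m$ a bin
holds at most
\[ 18\cdot2^h(3/4)^{5h}\,\Gamma\ \le\ 2^{5-h}\,\Gamma \]
items. There are at least $2^{-19}M\Gamma$ items, so $\opt\ge2^{h-24}M$.

A polynomial-time algorithm with AAR below $2^{h-24}$ would tell these two cases apart, contradicting
Hypothesis~\ref{hyp}. The theorem follows with $c=2^{1/(2c_0)}$.
\end{proof}

\appendix

\section{Details of the Analysis of \gp}

\subsection{The Random Stretch}\label{sec:scheme}

We prove Theorem~\ref{thm:scheme}. To avoid fractions, we rescale the domain and range of all
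stretches to $[0,6]$. A slot of length $6$ is \emph{full}. By Definition~\ref{def:stretch}(ii), it
gives $n\le6$ copies whenever $n\ell\le6$.

Let $0<\rho\le1/100$, $\delta=\rho/100$, $\eta=\delta/100$ and $\lambda=1+\eta$.
A slot of length at least $n\ell+10\eta$ gives $n$ copies, because then $n\ell\le6$.

Write $\langle u\rangle=\min(6,\max(0,u))$. Let $\Omega$ be the set of points of $[0,6]$ within
distance $\rho$ of $\{0,2,4,6\}$. Its length is $6\rho$. Define $A(x)=B(x)=C(x)=0$ for $x<\delta$.
For $x\ge\delta$, define
\[ A(x)=6,\qquad
B(x)=\begin{cases}2\lambda x&x\le1\\ \langle3\lambda x\rangle&x>1,\end{cases}\qquad
C(x)=\begin{cases}\lambda x&x\le2\\ \langle2\lambda x\rangle&x>2.\end{cases} \]
For all $x\in[0,6]$ and $s\in\{1,3\}$, define
\[ G_s(x)=\left\langle3+s\lambda(x-3)+\tfrac\delta2\sgn(x-3)\right\rangle,\qquad
Z(x)=\frac{|\Omega\cap[0,x]|}\rho. \]
Let $F^*(x)=6-F(6-x)$ be the mirror image of $F$. We pick one of nine maps, with probabilities
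proportional to the following weights.
\begin{center}
\begin{tabular}{|l|c|c|c|c|}
\hline
Map & $A,\ A^*$ & $B,\ B^*,\ C,\ C^*,\ G_3$ & $G_1$ & $Z$\\ \hline
Weight of each & 1 & 4 & 6 & $36\rho$\\ \hline
\end{tabular}
\end{center}
The total weight is $28+36\rho$. The \emph{score} of an interval is the weighted sum of its numbers
of copies. We show that every interval $(a,b)$ has score at least $18$. The theorem then follows by
taking $\rho$ small.

We first note some properties of $G_s$.
\begin{enumerate}
\item[(G1)] The truncation $\langle\cdot\rangle$ has no effect on $G_1$ in $[\delta,6-\delta]$, or on
$G_3$ in $[2+\delta,3]$. So $G_s$ gives $s$ copies of an interval inside the respective range.
\item[(G2)] $G_3(x)=0$ for $x\le2$, and $|G_3(x)-3(x-2)|\le\delta$ for $2\le x\le3$.
\item[(G3)] If $3-3/s\le a<3<b\le3+3/s$, then $G_s$ gives $s$ copies. Indeed, $s\ell\le6$, and the
slot is either full or has length at least $s\ell+\delta/2$.
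\item[(G4)] If $a<2$ and $b>3$, the slot of $G_3$ is either full or has length at least
$3(b-2)+\delta/2\ge\ell+\delta/2$. So $G_3$ gives one copy.
\end{enumerate}

If $(a,b)\subseteq\Omega$, then $Z$ gives $\lfloor1/(\lambda\rho)\rfloor\ge1/(2\rho)$ copies, and the
score is at least $18$. So assume that $(a,b)\not\subseteq\Omega$. Then
\begin{equation}\label{eq:long}
\ell\ge99\delta\quad\text{whenever $[a,b]$ has a point within $\delta$ of $0$ or $2$.}
\end{equation}
By symmetry, assume that $a\le6-b$. In particular, $a<3$.

\medskip\noindent\textbf{Case 1: $a<\delta$.}
Here $b>\delta$, and $A(a)=B(a)=C(a)=0$. The following numbers of copies can be read off from the
definitions, using (G3) and (G4) for the last row.
\begin{center}
\begin{tabular}{|c|ccccc|c|}
\hline
 & $A$ & $B$ & $C$ & $G_3$ & $G_1$ & Score\\ \hline
$b\le1$ & 6 & 2 & 1 & & & 18\\
$1<b\le2$ & 3 & 3 & 1 & & & 19\\
$2<b\le3$ & 2 & 2 & 2 & & & 18\\
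$b>3$ & & 1 & 1 & 1 & 1 & 18\\ \hline
\end{tabular}
\end{center}

\noindent\textbf{Case 2: $a\ge\delta$.}
Then $b\le6-\delta$, so $G_1$ contributes $6$ by (G1). It remains to find three copies from the maps
of weight $4$. We will use the bound $B(a)\le3a+6\eta$, which holds for $a\le2$.
\begin{enumerate}
\item[(a)] $b\le2$. The map $C$ gives one copy. If $B(b)<6$, then $B$ gives two. Otherwise
$b>2-\delta$, and the slot of $B$ has length at least $3(2-a)-6\eta\ge3\ell-6\eta$. By
\eqref{eq:long}, $B$ again gives two copies.

\item[(b)] $a<2<b\le3$. The slot of $C$ has length at least $2b-a-2\eta\ge2\ell+\delta-2\eta$, which
gives two copies. The slots of $B$ and $G_3$ have lengths at least $3(2-a)-6\eta$ and
$3(b-2)-\delta$. These add up to at least $3\ell-2\delta$. By \eqref{eq:long}, one of them gives a
copy.

\item[(c)] $2\le a<b\le3$. If $a\ge2+\delta$, then $G_3$ gives three copies by (G1). Otherwise
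\eqref{eq:long} applies. The slots of $G_3$ and $C$ have lengths at least $3\ell-2\delta$ and
$2\ell-6\eta$. They give two copies and one copy, respectively.

\item[(d)] $2\le a<3<b$. Then $b\le4$, and $G_3$ gives three copies by (G3).

\item[(e)] $a<2$ and $b>3$. The map $G_3$ gives one copy by (G4). So does $C$, since its slot has
length $6-\lambda a\ge\ell+(6-b)-2\eta$. We need one more copy.

If $b>4$, then $C^*$ gives it, by the same computation for the mirror image of $(a,b)$.

If $b\le4$ and $a\le1$, the slot of $B$ has length $6-2\lambda a\ge\ell+1-2\eta$, so $B$ gives it.

Finally, let $b\le4$ and $a>1$, so that $\ell<3$. If the slot of $G_3$ is full, it gives two copies.
Otherwise, by (G4), the slots of $G_3$ and $B$ have total length at least
\[ 3(b-2)+\delta/2+3(2-a)-6\eta\ \ge\ 3\ell+20\eta. \]
So either $G_3$ gives two copies or $B$ gives one.\qed
\end{enumerate}

\subsection{Structural Theorem}\label{sec:struct}

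We prove Theorem~\ref{thm:struct}. Let $K$ be the packed assortment. Set $y_i=1$ for $i\in K$, and
$y_i=0$ otherwise. We will choose a guess and construct $x$.

\paragraph{Step 1: medium items.}
The ranges $(\theta_{s+1},\theta_s]$ are disjoint, so an item is medium for at most $d$ of the
thresholds. Since $\vol(K)\le m$, for some threshold $\theta$ the medium items of $K$ have volume at
most $\eps2^{-d}m$. They contribute at most $\eps m$ to the objective. We fix this $\theta$ and remove
the medium items from the packing.

\paragraph{Step 2: bases.}
For each $j<d$, independently draw the stretch $F_j$ and a uniform $U_j\in(0,1)$. For $r\in[D]$,
associate the point $(r-U_j)/D$ with the cell $[(r-1)/D,r/D]$. In dimension $j$, an item receives the
cells whose points lie in its slot. These cells are consecutive. Items that were separated in
dimension $j$ receive disjoint sets of cells. A slot of length $s$ receives $Ds$ cells in
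expectation, and almost surely at least $\lfloor Ds\rfloor$ cells.

Let the item's side in dimension $j$ be $\ell$, and let $n$ be the number of copies given by $F_j$.
Cut the item's cells into as many runs of $\lceil D\ell\rceil$ cells as possible.
\begin{itemize}
\item If the side is short, each cell is a run. Since $s\ge n\ell$, the expected number of runs is at
least $p_jD\ell$.
\item If the side is long, there are at least $n$ runs. Under Definition~\ref{def:stretch}(i), we have
$Ds\ge n(D\ell+1)\ge n\lceil D\ell\rceil$, because $D\eta\theta\ge1$. Under (ii), $D/n$ is an integer
that is at least $D\ell$. So the expected number of runs is at least $p_j$.
\end{itemize}

Replace the item by one box for each way of choosing a run in every base dimension. These boxes keep
the item's interval in dimension $d$, and they have the base of $\shape(i)$. All the boxes in a bin
are pairwise disjoint. By independence, the expected number of boxes produced by item $i$ is at least
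\begin{equation}\label{eq:boxes}
\frac1P\prod_{j<d:\ \ell_j(i)\text{ short}}D\,\ell_j(i).
\end{equation}

\paragraph{Step 3: short heights.}
Call an item or a box \emph{tall} if its height is long, and \emph{flat} otherwise. A bin has at most
$D^{d-1}/\theta$ tall boxes. Draw a uniform $U\in(0,1)$, and consider the \emph{levels} $(r-U)/D'$ for
$r\in[D']$. A level is \emph{bad} for a bin if it is within $1/D'$ of $0$, of $1$, or of the top or
bottom of a tall box. Each bin has at most $12D^{d-1}/\theta\le\eps D'$ bad levels.

The flat boxes that cross a given level have disjoint bases. If the level $z$ is not bad, replace
each of them by a container with the same base that occupies $(z,z+1/D')$ in dimension $d$.
This container meets no tall box: a tall box with an overlapping base does not cross $z$, and it has
no top or bottom within $1/D'$ of $z$. If the level is bad, take a new bin and stack $D'$ copies of
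this layer of containers in it. Then delete all the original flat boxes.

Give each of the $m$ original bins weight $1$, and each new bin weight $1/D'$. The total weight is at
most $(1+\eps)m$. A flat box of item $i$ crosses a level with probability $D'\ell_d(i)$, and in that
case it produces containers of total weight $1$.

Take expectations and multiply all weights by $P$. We obtain a weighted family of packings of total
weight at most $(1+\eps)Pm$. By \eqref{eq:boxes}, each regular item $i\in K$ produces weight at least
$w(i)$ in this family. A flat item produces containers of shape $\shape(i)$. A tall item produces
boxes with the base of $\shape(i)$ and height exactly $\ell_d(i)$.

\paragraph{Step 4: long heights.}
A tall item has volume at least $w(i)\theta/D^{d-1}$. So the tall items of $K$ have total demand at
most $D^{d-1}m/\theta$. Let $g=\eps m/D^{d-1}$. Start with $H=\{\theta,1\}$, and scan the heights of
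the tall items in increasing order. Add the current height to $H$ whenever the demand seen since the
last addition exceeds $g$. This adds at most $D^{2d-2}/(\eps\theta)$ heights, so $(\theta,H)$ is a
guess. The items whose heights lie strictly between two consecutive elements of $H$ have total demand
at most $g$.

Round the height of each tall box down to $H$, so that every packing in the family becomes a
configuration. For each of the $D^{d-1}$ bases, add with weight $g$ a bin holding one container of
that base and height $1$. This costs $\eps m$.

Fix a base and a height $u\in H$. Consider the tall items whose shapes have this base and height at
least $u$. Those with $\ell_d(i)\ge u$ produced boxes that still have height at least $u$. The others
have total demand at most $g$. So the weight of containers with this base and height at least $u$
covers the demand of all these items. We can therefore serve the demands in decreasing order of
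height, shortening containers when necessary. Shortening a container preserves feasibility of its
configuration.

Let $x_C$ be the final weight of configuration $C$. Then $(x,y)$ is feasible, and its value is at most
$(1+\eps)Pm+2\eps m$.\qed

\section{Construction of the Tags}\label{sec:tags}

This section proves Lemma~\ref{lem:tags}. Part (b) requires the product sets to cover all tuples,
although the reduction does not know a satisfying assignment. We arrange this by making a typical
tuple reveal nothing about the assignment.

\subsection{Sharing the Equations Among Three Parties}

Apply Theorem~\ref{thm:pcp} to $\varphi$. Replace each clause $l_1\vee l_2\vee l_3$ by the two
equations $u=(1+l_1)(1+l_2)$ and $u(1+l_3)=0$ over $\mathbb F_2$, where $u$ is a new variable.
We get $\nu$ equations $f_e(x)=0$ of degree at most $2$, where we may assume
$m\le\nu\le m(\log m)^{O(1)}$. After adding dummy variables, each equation involves exactly three
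variables. Each variable occurs in $O(1)$ equations. If $\varphi$ is satisfiable, the system has a
solution. Otherwise every assignment violates at least $\eps_0\nu$ equations, for an absolute constant
$\eps_0>0$.

Write $x=x^0+x^1+x^2$, with superscripts in $\mathbb Z_3$. We call $x^i_v$ a \emph{share} of variable
$v$. Each monomial of $f_e(x^0+x^1+x^2)$ involves at most two superscripts. So we can write
\[ f_e(x^0+x^1+x^2)=\sum_{i\in\mathbb Z_3}f_{e,i}(x^i,x^{i+1}), \]
where $f_{e,i}$ involves only the variables of $e$.

A \emph{position} is a pair $(e,i)$. It holds four bits: the shares $x^i_v$ of the three variables of
$e$, and a \emph{mask} $s^i_e$. A \emph{literal} is a position together with values for its four
bits. There are $3\nu$ positions and $48\nu$ literals. Two literals \emph{conflict} if they give
different values to the same share or mask, or if their positions are $(e,i)$ and $(e,i+1)$ and they
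violate
\begin{equation}\label{eq:mask}
f_{e,i}(x^i,x^{i+1})=s^i_e+s^{i+1}_e.
\end{equation}

A \emph{labeling} chooses one literal at each position. Given a solution $x$, we draw an \emph{honest}
labeling as follows. Choose uniformly random shares that add up to $x$. Then, independently for each
$e$, choose uniformly one of the two triples of masks that satisfy \eqref{eq:mask} for all $i$.
These triples exist because $f_e(x)=0$, and they are complements of each other.

A set $S$ of positions is \emph{safe} if it does not hold all three shares of any variable. Let
$r(S)$ be the number of distinct shares it holds plus the number of distinct equations it involves.

\begin{lemma}\label{lem:zk}
If $S$ is safe, there are exactly $2^{r(S)}$ ways to choose pairwise non-conflicting literals at its
positions. If $\varphi$ is satisfiable, an honest labeling restricted to $S$ is uniform over these
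choices.
\end{lemma}

\begin{proof}
The set $S$ has at most two positions of each equation. So a conflict-free choice consists of
arbitrary values for the shares and for one mask of each equation involved. A second mask, if there
is one, is determined by \eqref{eq:mask}. In an honest labeling, any two shares of a variable are
independent uniform bits. Given all the shares, one mask from each equation gives further independent
uniform bits.
\end{proof}

\begin{lemma}\label{lem:sound}
Suppose $\varphi$ is unsatisfiable, and let $\gamma=\eps_0/51$. Let $A_1,\dots,A_{17}$ be sets of
literals such that no two literals from different sets conflict. Then $|A_b|\le(1-\gamma)3\nu$ for
some $b$.
\end{lemma}

\begin{proof}
If a position occurs in two or more of the sets, it has the same unique literal in all of those sets.
Call a position \emph{common} if it occurs in all $17$ sets. A common position contributes $17$ to
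$\sum_b|A_b|$. Any other position contributes at most $16$, since it has only $16$ literals.

The literals at common positions do not conflict, because any two of them can be taken from $A_1$ and
$A_2$. So they define values for some of the shares. Set the other shares to $0$, and let
$x=x^0+x^1+x^2$. If all three positions of $e$ are common, summing \eqref{eq:mask} over $i$ gives
$f_e(x)=0$. Hence at least $\eps_0\nu$ positions are not common, and
$\sum_b|A_b|\le(51-\eps_0)\nu$.
\end{proof}

\subsection{Random Tags}

Let
\[ L=\lceil\sqrt\nu\ln\nu\rceil,\qquad\kappa=2^{\lfloor\gamma L/(2h)\rfloor},\qquad
t=\lceil\sqrt\nu\rceil,\qquad M=2\nu\cdot16^{17L}. \]
Then $R=\kappa^h=2^{\Theta(L)}$ and $(1-\gamma)^L\le R^{-2}$.

Each $V_b$ has $N=16^LR/2$ tags. Each tag carries a sequence of $L$ independent uniformly random
literals. Tags are regarded as distinct even if their sequences coincide.

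A tuple $\tau$ thus carries $17L$ literals. Let $S(\tau)$ be their set of positions, and let
$\Delta(\tau)=68L-r(S(\tau))$. Define $\mu(\tau)=\nu2^{\Delta(\tau)}$ if $S(\tau)$ is safe,
$\Delta(\tau)\le\ln^3\nu$, and no two literals of $\tau$ conflict. Otherwise define $\mu(\tau)=0$.
The bounds on the parameters and the running time in Lemma~\ref{lem:tags} are immediate. We check its
three parts.

\paragraph{Part (a).}
Call two positions \emph{close} if their equations have a variable in common. Each position is close
to $O(1)$ positions. Fix a tuple, and reveal its $17L$ positions one at a time. A position that is
not close to an earlier one increases $r$ by $4$. So $\E[\Delta]=O(L^2/\nu)=O(\ln^2\nu)$.
An unsafe set has three pairwise close positions, which happens with probability $O(L^3/\nu^2)=o(1)$.
Hence, with probability $1-o(1)$, the set $S(\tau)$ is safe and $\Delta(\tau)\le\ln^3\nu$.

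Given such positions, Lemma~\ref{lem:zk} shows that the literals are conflict-free with probability
$2^{r}/2^{68L}=2^{-\Delta}$. Therefore $\E[\mu(\tau)]=(1-o(1))\nu$.

Tuples with no common tag are independent. So the variance of $\sum_\tau\mu(\tau)$ is at most
$17N^{33}\nu^24^{\ln^3\nu}=o(N^{34})$. By Chebyshev's inequality, with probability $1-o(1)$,
\[ \sum_\tau\mu(\tau)\ge\nu N^{17}/2=2^{-19}MR^{17}. \]

\paragraph{Part (b).}
For a labeling $\sigma$, let $U_b(\sigma)$ be the set of tags in $V_b$ whose literals all belong to
$\sigma$. Its size is binomial with mean $R/2$, so it exceeds $R$ with probability at most
$e^{-R/6}$. There are $16^{3\nu}$ labelings. So, with probability $1-o(1)$, we have
$|U_b(\sigma)|\le R$ for all $b$ and $\sigma$.

Fix such tags. Draw $M$ independent honest labelings $\sigma$, and take the product sets
$\prod_bU_b(\sigma)$. Let $\mu(\tau)>0$. By Lemma~\ref{lem:zk}, each product set contains $\tau$ with
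probability $2^{\Delta(\tau)}16^{-17L}$. So the number of product sets containing $\tau$ is binomial
with mean $2\mu(\tau)\ge2\nu$. It is less than $\mu(\tau)$ with probability at most $e^{-\nu/4}$.
There are only $2^{O(L)}$ tuples, so some choice of labelings covers them all as required.

\paragraph{Part (c).}
Fix a set $A$ of at most $(1-\gamma)3\nu$ literals. The expected number of tags in $V_b$ whose
literals all lie in $A$ is at most $N((1-\gamma)/16)^L\le1/R$. So the probability that there are at
least $t$ such tags is at most $R^{-t}=2^{-\Omega(\nu\ln\nu)}$. There are at most $2^{48\nu}$ sets
$A$. With probability $1-o(1)$, therefore, any $t$ tags of one $V_b$ together carry more than
$(1-\gamma)3\nu$ distinct literals.

Suppose sets $X_1,\dots,X_{17}$ as in (c) exist. Let $A_b$ be the set of literals carried by $X_b$.
Tags that occur together in a tuple of positive multiplicity carry no conflicting literals. So the
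sets $A_b$ contradict Lemma~\ref{lem:sound}.\qed

\section{Enlarged Bins and Strip Packing}\label{sec:other}

\begin{theorem}
For fixed $d\ge2$ and $\eps>0$, any $d$MCBP instance $\Ical$ can be packed in polynomial time into
$(1+\eps)\opt(\Ical)+O(1)$ bins with base sides $1+\eps$ and height $1$. Here $\opt(\Ical)$ refers to
unit bins.
\end{theorem}

\begin{proof}
Take a rational $\eta\in(0,1)$ with $\eta\le\eps$, and divide all base sides by $1+\eta$. The optimal
packing now lies in $[0,1/(1+\eta)]$ in each base dimension. The stretch $F(x)=\min(1,(1+\eta)x)$ has
efficiency $1$ on intervals in this range. Apply Theorems~\ref{thm:struct} and~\ref{thm:round} with
$P=1$ and a smaller value of $\eps$, and scale back.
\end{proof}

In multiple-choice strip packing, an assortment has to be packed into a strip with unit base and
minimum height.

\begin{theorem}
For fixed $d\ge2$ and $\eps>0$, multiple-choice strip packing in $d$ dimensions has a polynomial-time
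algorithm with AAR $(14/9)^{d-2}+\eps$.
\end{theorem}

\begin{proof}
Let the optimal height be $z$, and let $B$ be a large integer. Cut the optimal strip into slabs of
height $B$, and assign each item to the slab containing its bottom. This packs the items into
$\lceil z/B\rceil$ bins of height $B+1$. Scale these bins to unit cubes, and exchange dimensions $1$
and $d$. Every side in dimension $1$ is now less than $1/B$.

In dimensions $2,\dots,d-1$, use Theorem~\ref{thm:scheme}. Its margin $\eta$ can be assumed to be at
most $1/B$. In dimension $1$, use a stretch that is constant on a uniformly placed subinterval of
length $\eta/(1+\eta)$ and has slope $1+\eta$ elsewhere. An interval that misses this subinterval gets
one copy. So the efficiency on intervals shorter than $1/B$ is $1-O(1/B)$.

Run \gp, undo the scaling, and stack the bins. By Theorems~\ref{thm:struct} and~\ref{thm:round}, for
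large $B$ and small parameters the total height is at most $((14/9)^{d-2}+\eps)z+O(1)$.
\end{proof}

\end{document}
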